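\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Pst}{P_{\mathrm{st}}}
\newcommand{\Pdom}{P_{\mathrm{st}}^{\uparrow}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Capacitated edge connectivity via laminar families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the capacitated $k$-edge-connected spanning subgraph problem, every edge has a cost and a capacity, and we must buy a cheapest set of edges that gives each cut capacity at least $k$. The best approximation ratios previously known were $O(\log n)$ and $O(\log k)$. We give the first sublogarithmic ratio, namely $O(\log\log\min\{n,k\})$. The ratio is constant when the number of distinct capacities is bounded, and also when it suffices to reach connectivity $(1-\epsilon)k$ for a fixed $\epsilon>0$.

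Our guarantees are relative to the knapsack-cover relaxation, so they also bound its integrality gap. One step of the proof uses alignment with a laminar family, as in the work on thin trees of Klein and Olver. Whether a constant ratio is possible in general remains open.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected multigraph on $n$ vertices, in which each edge $e$ has a cost $c_e\ge0$ and a positive integer capacity $u_e$. A set $F\subseteq E$ is \emph{$\lambda$-connected} if the edges of $F$ crossing any cut have total capacity at least $\lambda$. The \emph{capacitated $k$-edge-connected spanning subgraph problem} (Cap-$k$-ECSS) asks for a cheapest $k$-connected set. Each edge can be bought at most once, and $k$ is given in binary.

With unit capacities this is the usual $k$-edge-connected spanning subgraph problem, which has a 2-approximation~\cite{KV94,Jai01}. Capacities change the picture. On two vertices the problem is already minimum knapsack, and the natural LP has unbounded integrality gap. Carr, Fleischer, Leung and Phillips~\cite{CFLP00} repaired this example by adding the \emph{knapsack-cover inequalities}, and their relaxation has since become the standard one. How well it can be rounded is a basic question in network design.

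\paragraph{Progress on Cap-$k$-ECSS.}
Goemans et al.~\cite{GGP94} gave an $O(k)$-approximation. Chakrabarty, Chekuri, Khanna and Korula~\cite{CCKK15} showed in 2011 that independent rounding of the knapsack-cover relaxation gives $O(\log n)$. Later work obtained ratios $\min\{k,2u_{\max}\}$~\cite{BCHI24} and $O(\lceil k/u_{\min}\rceil)$~\cite{BCGI24}. Most recently, Bansal, Cheriyan, Khanna and Simmons~\cite{BCKS25} obtained $O(\log k)$.

The two logarithms have different sources: a union bound over cuts in one case, and repeated augmentation over the scales of capacity in the other. To the best of our knowledge, it was open whether either the approximation ratio or the integrality gap is $o(\min\{\log n,\log k\})$.

\paragraph{Our results.}
We show that both are $O(\log\log\min\{n,k\})$. We do not reach a constant in general. We do reach one if there are boundedly many distinct capacities, or if the connectivity may fall short of $k$ by any fixed fraction.

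One step of our proof uses a notion from the work of Klein and Olver~\cite{KO23} on thin trees. They observed that rounding a point of the spanning tree polytope is much easier when it is \emph{aligned} with a laminar family. The point then splits into one independent part for each set of the family, and rounding errors do not pile up from one level to the next. With Yeoh~\cite{KOY26}, they went on to control all near-minimum cuts by reducing them to a laminar family.

Our proof has two similar steps, for covering constraints. Alignment lets us buy a $k/4$-connected set at four times the LP cost. From then on only near-minimum cuts need attention, and we express them through the laminar families of spanning trees that are thin on them. A laminar family has only linearly many traces on any set of edges. This is enough to round all scales of capacity at once, with no union bound over the cuts. A fuller overview is in Section~\ref{sec:overview}.

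\paragraph{Other related work.}
Our rounding uses \emph{quasi-uniform sampling}, which was introduced by Varadarajan~\cite{Var10}, improved by Chan, Grant, K\"onemann and Sharpe~\cite{CGKS12}, and extended to multi-cover by Bansal and Pruhs~\cite{BP16}. The degeneracy orderings and forced elements in Section~\ref{sec:rounding} come from this line of work. Among its consequences is a constant-factor approximation for capacitated covering of a single laminar family~\cite{CGKS12}, which is the closest precursor of our rounding theorem. Our separate treatment of large and small edges follows Chakrabarty, Grant and K\"onemann~\cite{CGK10}.

We also use Karger's observation~\cite{Kar00} that many trees of a packing cross a near-minimum cut at most twice, and a dyadic splitting of boxes in the style of Aronov, Ezra and Sharir~\cite{AES10}. What we add is a way to run quasi-uniform sampling against a whole tree packing, when no single tree is good for all the cuts, together with the reduction of Cap-$k$-ECSS to that setting.

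OpenAI~\cite{Ope26} recently announced a proof of the strong thin tree conjecture. Our proofs use neither that result nor the main theorems of~\cite{KO23,KOY26}.

\section{Preliminaries and Results}

\subsection{Notation}

A \emph{cut} is a set $S$ with $\emptyset\ne S\subsetneq V$. We write $\delta(S)$ for the edges with exactly one end in $S$, and $E(S)$ for those with both ends in $S$. For a partition $\cP$ of $V$, $\delta(\cP)$ is the set of edges joining different parts. For $z\in\R^E$ and $F\subseteq E$, let $z(F)=\sum_{e\in F}z_e$. The cost of a vector $x$ is $c(x)=\sum_e c_ex_e$. Logarithms are to base 2.

We assume that $n\ge2$, that costs are integers, that $E$ is $k$-connected, and that $u_e\le k$ for all $e$. The last assumption is harmless, since larger capacities can be lowered to $k$. For integers $i,j\ge0$, define the \emph{classes} and \emph{tails}
\[
E_i=\{e:2^i\le u_e<2^{i+1}\},\qquad E_{\ge j}=\{e:u_e\ge2^j\}.
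\]
Let $h$ be the number of nonempty classes. Then $h\le1+\log k$, and $h$ is at most the number of distinct capacities. There are exactly $h$ distinct nonempty tails.

\subsection{Polyhedral Background}

For $A\subseteq E$ and a cut $S$, let $R_A(S)=k-u(A\cap\delta(S))$ be the capacity that $S$ still needs once $A$ has been bought. The relaxation of~\cite{CFLP00} is
\begin{equation}\label{eq:lp}
\begin{aligned}
\min\quad&c(x)\\
\text{s.t.}\quad&\sum_{e\in\delta(S)\setminus A}\min\{u_e,R_A(S)\}\,x_e\ \ge\ R_A(S)&&\text{for all $(S,A)$ with $R_A(S)>0$},\\
&x\in[0,1]^E.
\end{aligned}
\end{equation}

The spanning tree polytope and its dominant are
\begin{align*}
\Pst(G)&=\{z\ge0: z(E)=|V|-1,\ z(E(S))\le|S|-1\text{ for all nonempty }S\subseteq V\},\\
\Pdom(G)&=\{z\ge0:z(\delta(\cP))\ge|\cP|-1\text{ for all partitions $\cP$ of $V$}\}.
\end{align*}
Both can be separated in polynomial time. Given $z\in\Pdom(G)$, one can find in polynomial time a distribution on polynomially many spanning trees with marginals at most $z$; see~\cite{Sch03,GLS88}. Summing over the parts of a partition shows that, for $w\ge0$ and $\lambda>0$,
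\begin{equation}\label{eq:nw}
w(\delta(S))\ge\lambda\text{ for all cuts }S\quad\Longrightarrow\quad w\in\tfrac\lambda2\Pdom(G).
\end{equation}

A family of sets is \emph{laminar} if any two members are disjoint or nested. A laminar family on $N$ points has fewer than $2N$ nonempty members. The next definition is a scaled form of the one in~\cite{KO23}.

\begin{definition}[Aligned]
Let $t>0$, let $w\in t\Pst(G)$, and let $\cL\subseteq2^V$ be laminar. A set $S$ is \emph{tight} if $w(E(S))=t(|S|-1)$. We say that $w$ is \emph{$\cL$-aligned} if every member of $\cL$ is tight.
\end{definition}

We need the standard uncrossing theorem for the spanning tree polytope.

\begin{theorem}[\cite{Goe06}; see also {\cite[Chapter 4]{LRS11}}]\label{thm:uncross}
For every $w\in t\Pst(G)$ there is a laminar family $\cL\ni V$ such that $w$ is $\cL$-aligned and the following holds. On the support of $w$, the incidence vector of $E(S)$ for any tight set $S$ is a linear combination of the incidence vectors of $E(S')$, $S'\in\cL$.
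\end{theorem}

\subsection{Our Results}

Let $\OPT$ be the minimum cost of a $k$-connected set.

\begin{theorem}[Main]\label{thm:main}
There is a randomized algorithm, running in expected polynomial time, that always returns a $k$-connected set of cost at most
\[
O\bigl(\log(1+\min\{h,\log n\})\bigr)\cdot\OPT.
\]
The same factor bounds the integrality gap of \eqref{eq:lp}.
\end{theorem}

In particular, the ratio is $O(\log\log\min\{n,k\})$, and it is $O(1)$ for a bounded number of distinct capacities. The same proof shows that only the last small fraction of the connectivity costs more than a constant factor.

\begin{theorem}\label{thm:eps}
For any $0<\epsilon<1$, we can find in expected polynomial time a $(1-\epsilon)k$-connected set of cost $O(\log\log(4/\epsilon))\cdot\OPT$.
\end{theorem}

\subsection{Proof Overview}\label{sec:overview}

We combine two theorems. The first provides a base to build on.

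\begin{theorem}[Rounding an aligned point]\label{thm:base}
Suppose that $x\in[0,1]^E$ satisfies $\sum_{e\in\delta(S)}u_ex_e\ge k$ for all cuts $S$. Then we can find in polynomial time a $k/4$-connected set of cost at most $4c(x)$.
\end{theorem}

Given a $\lambda$-connected set $A$, with $\lambda>0$, call a cut $S$ \emph{small} if $u(A\cap\delta(S))<\frac54\lambda$. The second theorem rounds an arbitrary vector while nearly preserving its mass on each small cut, within each class and within a chosen collection of tails.

\begin{theorem}[Rounding on small cuts]\label{thm:rounding}
For all $g\ge0$ and $n\ge2$ there is a positive integer $L=O(\log(2+\min\{g,\log n\}))$ with the following property. Let $A$ be $\lambda$-connected, let $y\in[0,1]^E$, and let $\cB$ consist of all the classes and at most $g$ tails. Then we can sample in polynomial time a set $Z\subseteq E$ such that:
\begin{enumerate}[i)]
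\item $\Pr[e\in Z]\le6y_e$ for every edge $e$, and
\item with probability one, $|Z\cap B\cap\delta(S)|\ge\frac12y(B\cap\delta(S))-L$ for every $B\in\cB$ and every small cut $S$.
\end{enumerate}
\end{theorem}

To obtain Theorem~\ref{thm:main}, we start from the set given by Theorem~\ref{thm:base} and apply Theorem~\ref{thm:rounding} to an $O(L)$ multiple of the LP solution. The knapsack-cover inequalities ensure that this repairs every small cut. The connectivity therefore grows by a factor of $5/4$ or reaches $k$, and seven rounds suffice. This reduction is in Section~\ref{sec:reduction}.

Theorem~\ref{thm:rounding} is proved in Section~\ref{sec:rounding}. If a spanning tree crosses a cut at most twice, the cut breaks into a bounded number of pieces of the tree's fundamental cuts. Because the fundamental cuts are laminar, there are few pieces of any given size. We can then discard half of the lightest edges at random, and repair the damage by forcing a few of them back in. Different cuts need different trees, so each tree of a packing proposes its own repairs, and we keep the edges proposed by a noticeable fraction of the trees.

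\section{Reduction to Small Cuts}\label{sec:reduction}

We begin with the lemma that uses alignment. It may discard many edges, but a cut only needs to pay for one of them.

\begin{lemma}\label{lem:aligned}
Let $G$ be a loopless multigraph with costs $c\ge0$ and real capacities $0<a_e\le U$. Suppose that $y\in[0,1]^E$ and $(a_ey_e)_{e\in E}\in t\Pdom(G)$, where $t>0$. Then we can find in polynomial time a set $F$ with $c(F)\le c(y)$ and $a(F\cap\delta(X))\ge t-U$ for all cuts $X$.
\end{lemma}

\begin{proof}
Let $w$ be an optimal extreme point of
\[
\min\Bigl\{\sum_e c_ew_e/a_e:\ w\in t\Pst(G),\ 0\le w\le a\Bigr\}.
\]
By hypothesis this LP is feasible and has value at most $c(y)$. Let $F=\{e:w_e=a_e\}$, so that $c(F)\le c(y)$. Call $e$ \emph{fractional} if $0<w_e<a_e$.

Take $\cL$ from Theorem~\ref{thm:uncross}. For $S\in\cL$, let $K_S$ be the set of edges for which $S$ is the smallest member of $\cL$ containing both ends. Each $K_S$ has at most one fractional edge. Indeed, suppose that $e,f\in K_S$ are distinct and fractional. For every $S'\in\cL$, the set $E(S')$ contains both or neither of them. Moving weight from $e$ to $f$, or back, thus preserves the equations for $\cL$, and hence those for all tight sets. A small enough move in either direction is feasible, contradicting the choice of $w$.

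Now fix a cut $X$, and let $S$ be a minimal member of $\cL$ that meets both $X$ and its complement. By minimality, $E(S)\cap\delta(X)\subseteq K_S$. By alignment,
\begin{align*}
w(E(S)\cap\delta(X))&=w(E(S))-w(E(S\cap X))-w(E(S\setminus X))\\
&\ge t(|S|-1)-t(|S\cap X|-1)-t(|S\setminus X|-1)=t.
\end{align*}
At most one of these edges is fractional, and it has weight at most $U$. So those in $F$ have capacity at least $t-U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Let $y_e=\min\{1,4x_e\}$ and $a_e=\min\{u_e,k/4\}$. Let $F_0$ consist of the edges with $y_e=1$ and $u_e\ge k/4$. Contract $F_0$ and delete loops to obtain $G'$. If $G'$ has a single vertex, return $F_0$.

Otherwise, every edge of $G'$ satisfies $a_ey_e\ge u_ex_e$. If $y_e=1$, this is because $a_e=u_e$. If $y_e<1$, it is because $y_e=4x_e$ and $4a_e\ge u_e$. By \eqref{eq:nw}, the vector $(a_ey_e)$ lies in $\frac k2\Pdom(G')$. Apply Lemma~\ref{lem:aligned} to $G'$ with $t=k/2$ and $U=k/4$, and let $F$ be the result.

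A cut of $G$ is either crossed by $F_0$ or is a cut of $G'$. In both cases $F_0\cup F$ gives it capacity at least $k/4$. Finally, $c(F_0\cup F)\le c(y)\le4c(x)$.
\end{proof}

Once there is a base, the small cuts can be described by spanning trees.

\begin{lemma}[cf.~\cite{Kar00}]\label{lem:trees}
Given a $\lambda$-connected set $A$, we can find in polynomial time a distribution $\mu$ on polynomially many spanning trees such that every small cut $S$ satisfies
\[
\Pr_{T\sim\mu}\bigl[\,|T\cap\delta(S)|\le2\,\bigr]\ge\tfrac14.
\]
In particular, the small cuts can be listed in polynomial time.
\end{lemma}

\begin{proof}
By \eqref{eq:nw}, we can choose $\mu$ supported on spanning trees in $A$, with marginals at most $2u_e/\lambda$. For a small cut $S$, the expectation of $|T\cap\delta(S)|$ is then less than $5/2$. Every tree crosses $S$ at least once. So the probability $p$ in question satisfies $p+3(1-p)<5/2$, which gives $p>1/4$. To list the small cuts, try every set of one or two edges in every tree of the support.
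\end{proof}

Algorithm~\ref{alg:main} has a target connectivity $\kappa\le k$. For Theorem~\ref{thm:main} we take $\kappa=k$, and for Theorem~\ref{thm:eps} we take $\kappa=(1-\epsilon)k$. Let $\cB$ consist of all classes and all nonempty tails $E_{\ge\lceil\log R\rceil}$, where $R$ ranges over the integers with $k-\kappa<R\le k$. The number $g$ of these tails is at most $h$. When $\kappa=(1-\epsilon)k$, it is also at most $\log(1/\epsilon)+2$. Take $L$ from Theorem~\ref{thm:rounding}, and set
\[
\alpha=10L+4.
\]

\begin{algorithm}[ht]
\caption{Round $x\in[0,1]^E$, or find a constraint of \eqref{eq:lp} that it violates}\label{alg:main}
\begin{algorithmic}[1]
\State Using a minimum cut computation, check the constraints $(S,\emptyset)$. Return one if it is violated.
\State Let $A$ be the set from Theorem~\ref{thm:base}, together with all edges with $x_e\ge1/\alpha$. Let $\lambda\gets k/4$.
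\While{$\lambda<\kappa$}
\State List the cuts $S$ with $u(A\cap\delta(S))<\min\{\kappa,\frac54\lambda\}$.\label{step:list}
\State If $x$ violates the constraint $(S,A)$ for a listed cut $S$, return that constraint.
\State Let $y_e=\alpha x_e$ for $e\notin A$, and $y_e=0$ for $e\in A$.
\State Sample $Z$ using Theorem~\ref{thm:rounding}, repeating until $c(Z)\le12\alpha c(x)$.\label{step:sample}
\State $A\gets A\cup Z$ and $\lambda\gets\min\{\kappa,\frac54\lambda\}$.
\EndWhile
\State Return $A$.
\end{algorithmic}
\end{algorithm}

The vector $y$ lies in $[0,1]^E$, since $A$ contains every edge with $x_e\ge1/\alpha$.

\begin{lemma}\label{lem:augment}
Suppose that $A$ is $\lambda$-connected at the start of an iteration, and that no violated constraint is found. Then every cut $S$ listed in step~\ref{step:list} satisfies $u(Z\cap\delta(S))\ge R_A(S)$.
\end{lemma}

\begin{proof}
The cut $S$ is small, and $R=R_A(S)$ is an integer with $k-\kappa<R\le k$. Let $j=\lceil\log R\rceil$, so that $R\le2^j<2R$. Write $m_i=y(E_i\cap\delta(S))$ and $m_{\ge j}=y(E_{\ge j}\cap\delta(S))$. Multiplying the constraint $(S,A)$ by $\alpha$ gives
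\[
R\,m_{\ge j}+\sum_{i<j}2^{i+1}m_i\ge\alpha R.
\]
If $m_{\ge j}>2L$, then Theorem~\ref{thm:rounding} shows that $Z$ contains an edge of $E_{\ge j}\cap\delta(S)$. This edge alone has capacity at least $R$. Otherwise, we apply the theorem to each class below $j$ and get
\[
u(Z\cap\delta(S))\ge\sum_{i<j}2^i\bigl(\tfrac12m_i-L\bigr)\ge\frac{(\alpha-2L)R}{4}-2LR=R.\qedhere
\]
\end{proof}

We now prove the main results, assuming Theorem~\ref{thm:rounding}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:eps}]
Since $y$ vanishes on $A$, the set $Z$ is disjoint from $A$. Lemma~\ref{lem:augment} thus shows that $A$ remains $\lambda$-connected throughout. There are at most seven iterations, as $(5/4)^7>4$. By Markov's inequality, each attempt in step~\ref{step:sample} succeeds with probability at least $1/2$. So in expected polynomial time, Algorithm~\ref{alg:main} returns either a violated constraint or a $\kappa$-connected set of cost at most $\beta c(x)$, where
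\[
\beta=4+\alpha+7\cdot12\alpha=O(L).
\]
Running it on an optimal solution of \eqref{eq:lp} proves the bound on the integrality gap.

We do not know how to separate \eqref{eq:lp}, so we use the round-or-cut method, as in~\cite{CFLP00,CCKK15}. For an integer $\tau$, run the ellipsoid method~\cite{GLS88} on the constraints of \eqref{eq:lp} together with $c(x)\le\tau$. Check the bounds on $x$ and the cost constraint directly, and use Algorithm~\ref{alg:main} as the oracle for the rest. This either produces a $\kappa$-connected set of cost at most $\beta\tau$, or certifies that $\tau<\OPT$. Binary search on $\tau$ then gives a $\kappa$-connected set of cost at most $\beta\cdot\OPT$. The two theorems follow from the two bounds on $g$.
\end{proof}

\section{Rounding on Small Cuts via Laminar Families}\label{sec:rounding}

We now prove Theorem~\ref{thm:rounding}. Fix $A$, $\lambda$ and $\cB$, and let $\mu$ be the distribution from Lemma~\ref{lem:trees}. For $Q,X\subseteq E$, we call $Q\cap X$ the \emph{trace} of $Q$ on $X$.

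\begin{definition}[Sparse family]
A family $\cQ\subseteq2^E$ is \emph{$\varphi$-sparse} if, for every $X\subseteq E$ and every integer $d\ge1$, its members have at most $\varphi d^2|X|$ distinct nonempty traces on $X$ of size at most $d$.
\end{definition}

Our first goal is to break the cuts that a tree crosses at most twice into members of a sparse family. We give two constructions. The first yields the bound in terms of $g$.

\begin{lemma}\label{lem:laminar}
For every spanning tree $T$, we can construct in polynomial time a $16(1+g)$-sparse family such that, whenever $|T\cap\delta(S)|\le2$ and $B\in\cB$, the set $B\cap\delta(S)$ is a disjoint union of at most four members.
\end{lemma}

\begin{proof}
Root $T$ and number the vertices $1,\dots,n$ in depth-first preorder. For $t\in T$, let $V_t$ be the set of vertices below $t$. The sets $V_t$ are intervals, and they form a laminar family. Order $V_t$ by the numbering. Order $V\setminus V_t$ by starting just after $V_t$ and wrapping around from $n$ to $1$.

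Each edge of $\delta(V_t)$ has an inner end, in $V_t$, and an outer end. A \emph{segment} at $t$ is the set of edges of $\delta(V_t)$ whose inner end lies in a given prefix or suffix of $V_t$, or else the set of those whose outer end lies in a given prefix or suffix of $V\setminus V_t$. The segments at $t$ form four chains under inclusion. Our family consists of all intersections of a segment with a member of $\cB$.

If $T\cap\delta(S)=\{t\}$, then $\delta(S)=\delta(V_t)$ is a segment. If $T\cap\delta(S)=\{t,t'\}$, then $\delta(S)$ is the disjoint union of $\delta(V_t)\setminus\delta(V_{t'})$ and $\delta(V_{t'})\setminus\delta(V_t)$. An edge of $\delta(V_t)$ lies outside $\delta(V_{t'})$ exactly when:
\begin{itemize}[-]
\item its inner end is in $V_t\setminus V_{t'}$, if $V_{t'}\subset V_t$;
\item its outer end is in $V_{t'}\setminus V_t$, if $V_t\subset V_{t'}$;
\item its outer end is in $V\setminus(V_t\cup V_{t'})$, if $V_t\cap V_{t'}=\emptyset$.
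\end{itemize}
In each case, the vertex set in question is the disjoint union of a prefix and a suffix of the relevant order, either of which may be empty. So $\delta(V_t)\setminus\delta(V_{t'})$ splits into two segments, and by symmetry $\delta(S)$ splits into four.

It remains to count traces. Fix $X$, and let $W$ be the set of endpoints of its edges. The traces on $X$ of the segments at $t$ are determined by $V_t\cap W$, and they are empty if this set is empty. By laminarity, there are at most $2|W|\le4|X|$ nonempty possibilities for $V_t\cap W$. A chain has at most $d$ nonempty members of size at most $d$. Hence the segments have at most $16d|X|$ nonempty traces of size at most $d$.

Apply this bound to $X\cap B$ for each $B\in\cB$. The classes are disjoint, so together they contribute at most $16d|X|$ traces. Each of the tails contributes at most $16d|X|$ more.
\end{proof}

For the bound in terms of $n$, we handle all tails together by treating capacity as a third coordinate. We need the following standard count (cf.~\cite{CS89}), and include a proof.

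\begin{lemma}\label{lem:orthant}
Given $m$ points in $\R^3$, not necessarily distinct,the orthants $\{p:p\le z\}$, $z\in\R^3$, cut out at most $2d^2m$ distinct nonempty subsets of size at most $d$.
\end{lemma}

\begin{proof}
Break ties within each coordinate by a small perturbation. Every subset that was cut out by an orthant still is. For such a subset $P$ with $1\le|P|\le d$, let $p\in P$ have the largest first coordinate and let $s\in P$ have the largest third coordinate. The subsets with a given pair $(p,s)$ form a chain, so there are at most $d$ of them. It suffices to show that at most $2dm$ pairs occur.

Let $Q\subseteq P$ be the set cut out by $(p_1,\max\{p_2,s_2\},s_3)$. It contains $p$ and $s$, and determines both. Among the pairs with $p_2\ge s_2$ and a fixed $p$, the sets $Q$ form a chain, so there are at most $d$ such pairs. The same is true of the pairs with $p_2<s_2$ and a fixed $s$.
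\end{proof}

\begin{lemma}\label{lem:dyadic}
Let $\ell=\lceil\log n\rceil+1$. For every spanning tree $T$, we can construct in polynomial time a $16\ell^2$-sparse family such that, whenever $|T\cap\delta(S)|\le2$ and $B\in\cB$, the set $B\cap\delta(S)$ is a disjoint union of at most $24$ members.
\end{lemma}

\begin{proof}
Number the vertices as before, and write $a_e<b_e$ for the ends of $e$. Consider the dyadic subintervals of $\{1,\dots,2^{\ell-1}\}$. Each vertex lies in $\ell$ of them. Call an interval \emph{anchored} if it is a prefix or suffix of a dyadic interval. Our family consists of the sets
\[
\{e\in B:a_e\in I,\ b_e\in J\},\qquad B\in\cB,\quad I,J\text{ anchored}.
\]

If $T$ crosses $S$ at most twice, then one side of the cut is $V_t$ or $V_t\mathbin{\triangle}V_{t'}$. This side is a union of at most two disjoint intervals, and the other side is a union of at most three. So $\delta(S)$ splits into at most six sets, each consisting of the edges between two disjoint intervals. Every interval splits into at most two anchored ones: unless it is a singleton, cut it at the midpoint of the smallest dyadic interval containing it. This gives at most $24$ members.

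To count traces on $X$, fix dyadic intervals $D,D'$ and let $X_{D,D'}=\{e\in X:a_e\in D,\ b_e\in D'\}$. Fix also one of the four choices of prefix or suffix for $I\subseteq D$ and $J\subseteq D'$. When $B$ is a tail, the traces are cut out by orthants from the points $(\pm a_e,\pm b_e,-u_e)$, $e\in X_{D,D'}$, with the signs determined by our choice. Lemma~\ref{lem:orthant} bounds the number of nonempty traces of size at most $d$ by $2d^2|X_{D,D'}|$, over all tails together. Applying the lemma to each class separately gives the same bound over all classes together. Since $\sum_{D,D'}|X_{D,D'}|=\ell^2|X|$, the total is at most $16\ell^2d^2|X|$.
\end{proof}

Set
\[
\varphi=16\min\{1+g,\ell^2\}.
\]
For each tree $T$ in the support of $\mu$, let $\cQ_T$ be the $\varphi$-sparse family given by the better of the two constructions. Call a set $C=B\cap\delta(S)$ a \emph{target} if $B\in\cB$ and $S$ is small. Say that $T$ is \emph{good} for $C$ if $C$ is a disjoint union of at most $24$ members of $\cQ_T$. By Lemma~\ref{lem:trees}, the trees that are good for any given target have probability at least $1/4$ under $\mu$.

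The next lemma is the heart of the rounding. It keeps each edge with probability close to $1/2$, while every target is certain to keep close to half of its edges.

\begin{lemma}[Halving]\label{lem:halving}
Let $X\subseteq E$, let $0<\eta<1$, and let $D$ be a positive integer. We can sample in polynomial time a set $X'\subseteq X$ such that:
\begin{enumerate}[i)]
\item $\Pr[e\in X']\le\frac12+\theta$ for every $e\in X$, where $\theta=\frac\varphi\eta\sum_{i\ge0}(2^iD)^3\exp(-2\eta^22^iD)$, and
\item with probability one, $|X'\cap C|\ge(\frac12-6\eta)|X\cap C|-24\eta D$ for every target $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the scales $d=D,2D,4D,\dots$, up to the first one that is at least $|X|$.

\emph{Orderings.} Fix a tree $T$ and a scale $d$. By sparsity, every nonempty $X_0\subseteq X$ has an edge that lies in at most $\varphi d^3$ of the traces of $\cQ_T$ on $X_0$ of size at most $d$. Starting from $X_0=X$, put such an edge last, remove it, and repeat. This orders $X$. Let $X_e$ be the set of edges up to and including $e$. Say that $e$ is \emph{responsible} for the traces of $\cQ_T$ on $X_e$ that contain $e$ and have size at most $d$. Each edge is responsible for at most $\varphi d^3$ traces.

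\emph{Sampling.} Let $Y$ contain each edge of $X$ independently with probability $1/2$. The same $Y$ is used for all trees and scales. We say that $T$ \emph{forces} $e$ if, at some scale $d$, the edge $e$ is responsible for a trace $P$ with
\[
|Y\cap P|<\tfrac12|P|-\eta d.
\]
Let $\Phi_T$ be the set of edges that $T$ forces. Define $f(e)=\Pr_{T\sim\mu}[e\in\Phi_T]$, which is a function of $Y$, and output
\[
X'=Y\cup\{e\in X:f(e)\ge\eta\}.
\]

\emph{Proof of i).} Since $|P|\le d$, Hoeffding's inequality shows that the displayed event has probability at most $\exp(-2\eta^2d)$. Summing over traces and scales gives $\Pr_Y[e\in\Phi_T]\le\eta\theta$ for each $T$. So $\mathbb E_Y[f(e)]\le\eta\theta$, and Markov's inequality gives $\Pr_Y[f(e)\ge\eta]\le\theta$.

\emph{Proof of ii).} Fix any outcome of $Y$. First consider a tree $T$ and a set $Q\in\cQ_T$. Let $N=|Q\cap X|$, and let $d$ be the smallest scale with $d\ge N$. Then $d\le D+2N$. List $Q\cap X$ as $e_1,\dots,e_N$ in the ordering for $(T,d)$.

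Let $r$ be the largest index with $e_r\notin\Phi_T$, or $0$ if there is none. If $r>0$, then $e_r$ is responsible for $\{e_1,\dots,e_r\}$, so $Y$ contains at least $r/2-\eta d$ of these edges. All later edges are in $\Phi_T$. In either case,
\[
|(Y\cup\Phi_T)\cap Q|\ge\tfrac12N-\eta d\ge(\tfrac12-2\eta)N-\eta D.
\]
Summing over at most $24$ disjoint sets $Q$, we find that every tree that is good for $C$ satisfies
\begin{equation}\label{eq:good}
|(Y\cup\Phi_T)\cap C|\ge(\tfrac12-2\eta)|X\cap C|-24\eta D.
\end{equation}

Now average \eqref{eq:good} over $T\sim\mu$, conditioned on $T$ being good for $C$. An edge of $X\setminus X'$ is not in $Y$, and it is in $\Phi_T$ with conditional probability at most $4f(e)<4\eta$. The average of the left-hand side is therefore at most $|X'\cap C|+4\eta|X\cap C|$. This proves ii).
\end{proof}

We finish by halving the lightest edges repeatedly. The errors are geometrically small in the early steps, so their sum does not depend on the number of steps.

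\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Let $\gamma=1/45000$. Let $L$ be the smallest integer with
\begin{equation}\label{eq:L}
\gamma L\ge8\qquad\text{and}\qquad600\,\varphi L^3\exp(-\gamma L)\le\tfrac12.
\end{equation}
Then $L=O(\log\varphi)=O(\log(2+\min\{g,\log n\}))$.

Round each positive $y_e$ up to a power of two. This gives a vector $z$ with $y\le z\le2y$ and $z\le1$. If $z=0$, return $Z=\emptyset$. Otherwise let $2^{-s_0}$ be its smallest positive entry, and note that $s_0$ is polynomial in the input size. For $s=s_0,s_0-1,\dots,1$, apply Lemma~\ref{lem:halving} with
\[
X=\{e:z_e=2^{-s}\},\qquad\eta=\eta_s=2^{-s/4}/300,\qquad D=2^sL.
\]
Double $z_e$ for $e\in X'$, and set $z_e=0$ for $e\in X\setminus X'$. At the end, $z$ is the incidence vector of a set $Z$, which we return.

To prove ii), fix a target $C$. Step $s$ changes $z(C)$ by
\[
2^{-s}\bigl(2|X'\cap C|-|X\cap C|\bigr)\ \ge\ -12\eta_s\,2^{-s}|X\cap C|-48\eta_sL\ \ge\ -12\eta_s\,z(C)-48\eta_sL,
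\]
where $z(C)$ is the value before the step. Since $\sum_{s\ge1}2^{-s/4}<6$, we have $\sum_s\eta_s<1/48$. It follows that
\[
|Z\cap C|\ge y(C)\prod_s(1-12\eta_s)-48L\sum_s\eta_s\ge\tfrac12y(C)-L.
\]

To prove i), let $\theta_s$ be the value of $\theta$ in step $s$. Conditioned on the earlier steps, step $s$ multiplies each $z_e$ by at most $1+2\theta_s$ in expectation. Writing $\xi=2^{i+s/2}$, the $i$th term of $\theta_s$ equals
\[
300\,\varphi L^3\cdot\xi^8\exp(-\gamma L\xi)\cdot2^{-5i-3s/4}.
\]
As $\gamma L\ge8$ and $\xi\ge1$, we have $\xi^8\exp(-\gamma L\xi)\le\exp(-\gamma L)$. Also $\sum_{i\ge0}\sum_{s\ge1}2^{-5i-3s/4}<2$. So \eqref{eq:L} gives $\sum_s\theta_s\le1/2$, and
\[
\Pr[e\in Z]\le2y_e\prod_s(1+2\theta_s)\le2\exp(1)\,y_e\le6y_e.\qedhere
\]
\end{proof}

\section{Conclusion}

The main question left open is whether Cap-$k$-ECSS has a constant-factor approximation, and whether \eqref{eq:lp} has constant integrality gap. Our analysis locates the remaining loss. With $g=0$, Theorem~\ref{thm:rounding} has $L=O(1)$, so edges that are small compared with the residual requirement of a cut cause no difficulty. The loss comes only from the tails, where one edge of large capacity can serve cuts at many different scales.

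We protect every tail on every small cut, although each cut needs only the tail determined by its own residual requirement. These requirements come from a cut function and so obey uncrossing inequalities, which we have not used. It would be interesting to know whether they suffice to remove the last factor.

Finally, we made no attempt to optimize constants, and our algorithm is randomized. We ask whether Lemma~\ref{lem:halving} can be replaced by a deterministic iterative relaxation argument of the kind used in~\cite{KO23}.

\end{document}
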